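\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ad}{{\rm ad}\,}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\I}{{\mathcal I}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\tX}{{\tilde X}}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{example}{Example}[section]

\title{Smooth approximation of locally flat domains\\ and its failure in dimension five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent It is shown that all bounded locally flat domains in $\R^m$ have interior and exterior approximations by diffeomorphic smooth domains if and only if $m\neq4,5$. The main case is $m=5$, where locally flat domains are constructed that are not homeomorphic to any bounded domain of class $C^\infty$, or even of class $C^0$. Their boundaries are non-smoothable $4$-manifolds with the homotopy type of $S^1\times L(3,1)$. The obstruction is a universal bound for a signature invariant of smooth manifolds of this homotopy type, proved by means of instantons on the infinite cyclic cover. The same bound yields infinitely many locally flat $2$-spheres in $S^4$ that no homeomorphism of $S^4$ can make smooth.
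\end{abstract}

\section{Introduction}

In this paper we determine the dimensions $m$ in which every bounded locally flat domain $\Omega\subset\R^m$ can be approximated, from both sides, by smooth domains diffeomorphic to $\Omega$. This is possible exactly when $m\ne4,5$. Most of the work concerns $m=5$, where the obstruction is a new restriction on smooth $4$-manifolds.

The question comes from Ball \& Zarnescu \cite{BZ}. They consider bounded domains of class $C^0$, those lying locally on one side of the graph of a continuous function. They prove \cite[Theorem 5.1]{BZ} that such a domain has interior and exterior approximations by domains of class $C^\infty$, each the image of $\Omega$ under a homeomorphism of $\R^m$ that is a diffeomorphism off $\partial\Omega$. The existence of such a homeomorphism forces $\Omega$ to be {\it locally flat}, meaning that $\bar\Omega$ and $\R^m\setminus\Omega$ are topological manifolds with boundary $\partial\Omega$. Thus the locally flat domains are the largest class for which the theorem could hold. In \cite[Remark 5.4]{BZ} it is suggested that approximation should be possible in this class when $m\neq4,5$, and the two remaining dimensions are not treated.

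We first confirm this suggestion (Theorem \ref{positive}); as was anticipated, classical smoothing theory suffices. For $m=4$ a counterexample follows quickly from the work of Freedman (Example \ref{four}). For $m=5$ we look for a closed $4$-manifold that has a locally flat embedding in $\R^5$ but no smooth structure. Such a manifold has signature zero and vanishing Kirby--Siebenmann invariant, so that the usual obstructions to smoothing are of no help.

Our examples are homotopy equivalent to $S^1\times L(3,1)$. For a manifold $X$ of this kind, the signature defect $\rho(X)$ of a hypersurface dual to the circle is a topological invariant up to sign (Lemma \ref{invariance}). It takes arbitrarily large values on manifolds that embed in $\R^5$ (Proposition \ref{fake}). Our main result (Theorem \ref{bound}) is that
$$|\rho(X)|<11\quad\mbox{whenever $X$ is smooth.}$$
This gives bounded locally flat domains in $\R^5$ that are not homeomorphic to any bounded domain of class $C^0$ (Theorem \ref{five}). As a by-product we obtain infinitely many locally flat $2$-knots in $S^4$ that are not topologically equivalent to smooth knots (Theorem \ref{knots}). They all have the group of the $2$-twist-spun trefoil. We know of no earlier example of a non-smoothable $2$-knot in $S^4$, or of a non-smoothable closed locally flat hypersurface in $\R^5$.

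The bound is proved as follows. The infinite cyclic cover of $X$ carries just two flat $SU(2)$ connections, $\theta$ and $\alpha$. A cobordism argument modulo $3$ on long finite covers of $X$ shows that, for every periodic metric, there are instantons of small energy running from $\theta$ to $\alpha$ and from $\alpha$ to $\theta$ (Proposition \ref{existence}). If $|\rho(X)|$ is large then, for one of the two orientations of $X$, one of these instantons has negative index. But instantons of negative index can be removed by a perturbation of the metric having a sufficiently long period (Proposition \ref{generic}).

\medskip
We turn to earlier work. That the homotopy type of $S^1\times L(p,q)$ contains infinitely many topological manifolds, and that there are corresponding families of topological $2$-knots, is known from topological surgery; see Kwasik \& Schultz \cite{KwS} and Hillman \cite[Chapters 11 and 15]{Hillman}. The invariant $\rho$ is that of Atiyah, Patodi \& Singer \cite{APS} and Casson \& Gordon \cite{CG}, and it was applied to cross-sections in this way by Ruberman \cite{Ruberman}.

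Gauge theory on periodic ends is due to Taubes \cite{Ta87}, who used it to study exotic structures on $\R^4$. Flat connections on homology copies of $S^1\times S^3$ were studied by Furuta \& Ohta \cite{FO}, and the relation of instantons to Seifert hypersurfaces of $2$-knots by Taniguchi \cite{Taniguchi}. Our cobordism argument adapts Donaldson's treatment of definite manifolds with torsion \cite{Do87}. The idea of using signature defects or Chern--Simons invariants to exclude ends of a moduli space goes back to Fintushel \& Stern \cite{FS} and Furuta \cite{Furuta}, and the instantons on the standard cylinders $L(p,q)\times\R$ were described by Austin \cite{Austin}. In our setting nothing is known about the fundamental group or Betti numbers of a smooth cross-section, so we work with the periodic manifold throughout. We use the standard theory of anti-self-dual connections as presented in \cite{DK}, and state the deeper results where they are needed.

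\section{Locally flat domains in dimensions other than four and five}

\begin{definition}\label{approx}
A bounded domain $\Omega\subset\R^m$ {\rm has smooth approximations} if there are bounded domains $\Omega_\eps$ of class $C^\infty$ and homeomorphisms $f_\eps$ of $\R^m$, $0<|\eps|<1$, such that

{\rm(i)} $\bar\Omega_\eps\subset\Omega_{\eps'}$ for $\eps'<\eps$, $\ \bigcup_{\eps>0}\Omega_\eps=\Omega$ and $\bigcap_{\eps<0}\Omega_\eps=\bar\Omega$;

{\rm(ii)} $f_\eps(\Omega)=\Omega_\eps$, the map $f_\eps$ is a diffeomorphism of $\R^m\setminus\partial\Omega$ onto $\R^m\setminus\partial\Omega_\eps$, and $f_\eps$ tends uniformly to the identity as $\eps\to0$.
\end{definition}

We need three classical facts. A {\it concordance} between two smooth structures on $M$ is a smooth structure on $M\times[0,1]$ that restricts to them at the two ends. `Small' means moving points by less than an arbitrarily prescribed positive continuous function.

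(a) If $N$ is a closed topological manifold and $\dim N\geq5$, every smooth structure on $N\times\R$ is concordant to a product structure \cite[Essay I, Theorem 5.1]{KS}.

(b) Let $M$ be a smooth manifold without boundary, $\dim M\geq5$, and let $C\subset M$ be closed. If a concordance starts from the given structure and is a product near $C\times[0,1]$, then there is a small diffeomorphism onto it from the product $M\times[0,1]$, equal to the identity on $M\times\{0\}$ and $C\times[0,1]$ \cite[Essay I, Theorem 4.1]{KS}.

(c) In dimensions at most $3$ every manifold is smoothable, and every homeomorphism of smooth manifolds becomes a diffeomorphism after a small change. No change is needed on a closed set near which it is already a diffeomorphism \cite{Moise,Munkres,Hamilton}.

\begin{theorem}\label{positive}
Let $m\geq2$, $m\neq4,5$. A bounded domain $\Omega\subset\R^m$ has smooth approximations if and only if it is locally flat.
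\end{theorem}

\begin{proof}
Necessity is clear. Let $\Omega$ be locally flat and $N=\partial\Omega$. By Brown's theorem \cite{Brown} there is an open embedding $c:N\times\R\to\R^m$ with $c(x,0)=x$ and $c^{-1}(\Omega)=\{t>0\}$, where $t$ is the coordinate on $\R$. We claim that $c$ and a smooth structure on $N$ can be chosen so that

(1) $c$ is a smooth embedding on $\{t\neq0\}$;

(2) for each $s>0$ there is a homeomorphism $h_s$ of $N\times\R$, moving points by less than $s$ and equal to the identity on $\{|t|\geq s\}$, such that $c\circ h_s$ is a smooth embedding.

If $m\geq6$, use (a) to choose a concordance from a product structure to the structure induced by $c$. Apply (b) over the open set $\{t\ne0\}$, moving points by less than $|t|/2$. The resulting map extends by the identity to a homeomorphism $H$ of $N\times\R\times[0,1]$. Composing $c$ with the restriction of $H$ to the top end gives (1). The concordance pulled back by $H$ is a product over $\{t\neq0\}$, and a second application of (b) gives (2). If $m\leq3$ we make the same two steps using (c).

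Let $\psi_\eps$ be a diffeomorphism of $\R$ with $\psi_\eps(0)=\eps$ that is the identity outside $[-2|\eps|,2|\eps|]$. Define
$$f_\eps=c\circ h_{|\eps|/2}\circ({\rm id}\times\psi_\eps)\circ c^{-1}$$
on the image of $c$, and as the identity elsewhere. Then $\Omega_\eps=f_\eps(\Omega)$ is bounded by the smooth hypersurface $c(N\times\{\eps\})$, and (i), (ii) hold.
\end{proof}

\section{A signature invariant}

From now on $G=\Z/3$ and $\omega:G\to U(1)$ is a nontrivial character. A manifold {\it over $G$} is one with a given regular $G$-cover, and $\C_\omega$ denotes the associated flat line bundle. For a compact oriented $4$-manifold $Z$ over $G$, let $\sigma_\omega(Z)$ be the signature of the intersection form on $H_2(Z;\C_\omega)$. The signature of the cover is $\sigma(Z)+2\sigma_\omega(Z)$. Since the signature of closed topological manifolds is multiplicative in finite covers \cite{Schafer}, we have $\sigma_\omega(Z)=\sigma(Z)$ when $Z$ is closed.

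If $Y$ is a closed oriented $3$-manifold over $G$, three copies of $Y$ bound a connected smooth manifold $Z$ over $G$, because $\Omega_3(BG)\cong\Z/3$. By Novikov additivity
\begin{equation}\label{rho}
\rho(Y)=\tfrac13\big(\sigma_\omega(Z)-\sigma(Z)\big)
\end{equation}
does not depend on $Z$. Nor does it depend on the choice of $\omega$.

\begin{definition}
A closed connected oriented topological $4$-manifold $X$ is {\rm of lens type} if $\pi_1(X)\cong\Z\times G$ and its universal cover $\hat X$ is homotopy equivalent to $S^3$.
\end{definition}

We write $\tX=\hat X/G$ for the infinite cyclic cover, $T$ for a generator of its deck group, and $X_n=\tX/\langle T^n\rangle$. Each $X_n$ is again of lens type. If $V$ is the flat line bundle given by any character of $G$, the cohomology of $\tX$ with coefficients in $V$ is a summand of that of $\hat X$, so that
\begin{equation}\label{acyclic}
H^1(\tX;V)=H^2(\tX;V)=0,
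\end{equation}
and likewise for homology. The Wang sequence gives $\chi(X)=0$. If $\eta$ is a unitary character of the fundamental group of a finite cover $X'$ of $X$, then $H^1(X';\C_\eta)$ has dimension $1$ if $\eta$ is trivial and $0$ otherwise. Hence by Poincar\'e duality
\begin{equation}\label{nob2}
H^2(X';\C_\eta)=0.
\end{equation}

A {\it cross-section} is a connected closed bicollared $3$-manifold in $\tX$ that divides it into neighbourhoods of its two ends. We orient it as the boundary of the negative side.

\begin{lemma}\label{invariance}
All cross-sections have the same invariant $\rho$.
\end{lemma}

\begin{proof}
After translating one of two cross-sections by a power of $T$, they cobound a compact manifold $C\subset\tX$. By \eqref{acyclic} its ordinary and twisted intersection forms vanish. Apply $\sigma_\omega=\sigma$ to the closed manifold formed from three copies of $C$ and the two manifolds used in \eqref{rho}.
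\end{proof}

We denote the common value by $\rho(X)$. Since $G$ is the torsion subgroup of $\pi_1(X)$, the number $|\rho(X)|$ depends only on the homeomorphism type of $X$.

\begin{proposition}\label{fake}
For each integer $r\geq1$ there are closed oriented topological $4$-manifolds $N_r$ and $N_r'$ with the following properties.

{\rm(i)} $N_r$ is of lens type, $|\rho(N_r)|=4r\pm\frac13$, and $N_r$ has a bicollared embedding in $S^5$.

{\rm(ii)} $\pi_1(N_r')=\langle a,t\mid a^3=1,\ tat^{-1}=a^{-1}\rangle$, and the double cover of $N_r'$ is of lens type, with the same value of $|\rho|$ as $N_r$.
\end{proposition}

\begin{proof}
Let $K$ be the connected sum of $r$ copies of the $(2,5)$ torus knot, and let $Y$ be obtained by $+3$ surgery on $K$, so that $H_1(Y)=G$. The $G$-cover of $Y$ is obtained by $+1$ surgery on a knot in the threefold branched cover of $K$, which is a connected sum of Poincar\'e homology spheres. Hence it is a homology sphere, and $\pi_1(Y)\to G$ has perfect kernel. The Tristram--Levine signature of $K$ at $e^{2\pi i/3}$ is $\pm4r$, and the surgery formula \cite[Lemma 3.1]{CG} gives $|\rho(Y)|=4r\pm\frac13$.

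We apply the plus construction of Freedman \& Quinn \cite[Theorem 11.1A]{FQ}, which is available because $G$ is finite. It provides a topological cobordism $P_0$ from $Y\times[0,1]$ to a $4$-manifold $Q$, a product along the boundary, with $\pi_1(P_0)=G$. The inclusion $Y\times[0,1]\to P_0$ induces the given map on $\pi_1$ and is a $\Z G$-homology equivalence, while $Q\to P_0$ is a homotopy equivalence. In particular both inclusions $Y\to Q$ are $\Z G$-homology equivalences.

Let $N_r$ be obtained by identifying the two boundary components of $Q$. By van Kampen's theorem $\pi_1(N_r)=\Z\times G$, and by the Mayer--Vietoris sequence the universal cover has the homology of $S^3$. Thus $N_r$ is of lens type, and $Y$ is a cross-section. Since $K$ is invertible, $Y$ has an orientation-preserving diffeomorphism acting as $-1$ on $H_1(Y)$. Using it for the identification we obtain $N_r'$, and (ii) follows in the same way.

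It remains to embed $N_r$. Identifying the two sides of $P_0$ gives a cobordism $P$ from $Y\times S^1$ to $N_r$. Both boundary inclusions are integral homology equivalences and are surjective on $\pi_1$. The manifold $Y$ embeds smoothly in $S^5$ \cite{Hirsch}, necessarily with trivial normal bundle. Hence $S^5=E_1\cup_{Y\times S^1}E_2$ with $E_1=Y\times D^2$. Consider
$$S=(E_1\cup P)\cup_{N_r}(P\cup E_2).$$
Its Mayer--Vietoris sequence is isomorphic to that of $S^5=E_1\cup E_2$, so that $S$ is a homology sphere. By van Kampen's theorem $\pi_1(S)$ is a quotient of $\pi_1(S^5)$. Therefore $S$ is homeomorphic to $S^5$ \cite{Newman}, and it contains $N_r$ with a bicollar.
\end{proof}

\begin{remark}\label{htype}{\rm
There is a degree one map $Y\to L(3,1)$, which is a $\Z G$-homology equivalence. By the uniqueness of Quillen's plus construction, $P$, and therefore $N_r$, is homotopy equivalent to $S^1\times L(3,1)$.}
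\end{remark}

\section{Instantons on the infinite cyclic cover}

In this section and the next $X$ is a {\it smooth} manifold of lens type with a Riemannian metric $g$. We also consider sequences of metrics on $\tX$, or on the covers $X_n$, that converge to $g$ uniformly with all derivatives. Constants may be taken to be the same for all members of such a sequence.

Choose a smooth $\tau:\tX\to\R$ with $\tau\circ T=\tau+1$ such that $Y_j=\tau^{-1}(j)$, $j\in\Z$, is a connected regular level set. Put $W_j=\tau^{-1}[j,j+1]$. The map $\pi_1(Y_j)\to G$ is onto. Otherwise the preimage of $Y_j$ in $\hat X$ would consist of three homologous components, whereas it has intersection number $1$ with a line joining the two ends.

The loops in $\tau^{-1}[j-2,j+2]$ that are contractible in $\tX$ form a subgroup of finite index in a finitely generated group. We may therefore fix an integer $R$ such that they are all contractible in $\tau^{-1}[j-R+1,j+R-1]$.

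All connections have structure group $SU(2)$. We write
$$\kappa(A)=\frac1{8\pi^2}\int\tr(F_A\wedge F_A),\qquad e_j=e_j(A)=\|F_A\|_{L^2(\tau^{-1}[j-R,j+R])}.$$
If $A$ is anti-self-dual (ASD) then $8\pi^2\kappa(A)$ is its energy $\int|F_A|^2$. Up to gauge there are exactly two flat connections on $\tX$: the trivial one $\theta$, and the connection $\alpha$ with holonomy $\omega\oplus\bar\omega$. As real bundles,
\begin{equation}\label{adjoint}
\ad\theta=\R\oplus\C,\qquad \ad\alpha=\R\oplus\C_\omega.
\end{equation}

\begin{lemma}\label{quiet}
There are $\eps_0,\delta_0>0$ and constants $C_k$ with the following properties. Let $A$ be ASD, and call the index $j$ {\rm quiet} if $e_j<\eps_0$.

{\rm(i)} If $j$ is quiet, there is a unique $\Gamma\in\{\theta,\alpha\}$, the {\rm label} of $j$, such that in some gauge $\|A-\Gamma\|_{C^k(W_{j-1}\cup W_j)}\leq C_ke_j$ for all $k$.

{\rm(ii)} Consecutive quiet indices have the same label $\Gamma$. Along any run of such indices there is a single gauge in which $\|A-\Gamma\|_{C^k(W_j)}\leq C_k(e_j+e_{j+1})$.

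{\rm(iii)} If $\kappa(A)\leq1$ and all $j\geq j_0$ are quiet, then in this gauge
$$\|A-\Gamma\|_{C^k(W_j)}\leq C_ke^{-\delta_0(j-j_0)}\quad\mbox{for }j\geq j_0.$$
The same holds at the negative end.
\end{lemma}

\begin{proof}
(i) By the small-energy estimates \cite[\S\S2.3, 4.4]{DK}, all covariant derivatives of $F_A$ are $O(e_j)$ on $\tau^{-1}[j-R+1,j+R-1]$. The holonomies round two fixed based loops that are homotopic in this set therefore differ by $O(e_j)$. Let $\ell\subset Y_j$ be a loop generating $G$. Since $\ell^3$ is contractible, the holonomy round $\ell$ is within $O(e_j)$ of an element $h$ with $h^3=1$. Let $\Gamma$ be the flat connection with holonomy $h$.

Cover $W_{j-1}\cup W_j$ by finitely many small balls and join their centres to the base point by fixed paths. Trivialize $A$ and $\Gamma$ on each ball by parallel transport along the path and then along radii. The connection forms of $A$ are $O(e_j)$ in every $C^k$. The transition functions are holonomies round loops homotopic to powers of $\ell$, so that those of $A$ and $\Gamma$ differ by $O(e_j)$ in every $C^k$. Thus the local identifications of the two bundles agree to within $O(e_j)$. We regard them as maps of quaternionic line bundles, average them by a partition of unity, and divide by the norm. This gives the required gauge. The trace of the holonomy round $\ell$ is close to $2$ or to $-1$, and this determines $\Gamma$.

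(ii) The labels of $j$ and $j+1$ can both be read from this trace. On $W_j$ the two gauges differ by a transformation $u$ with $\nabla_\Gamma u=O(e_j+e_{j+1})$. By the Poincar\'e inequality $u$ is within $O(e_j+e_{j+1})$ of a parallel transformation, and the latter extends to $\tX$ because $\pi_1(W_j)\to G$ is onto. We modify the second gauge by this parallel transformation, interpolate on $W_j$, and continue inductively.

(iii) Let $E_j$ be the energy of $A$ in $\{\tau\geq j\}$, and put $a=A-\Gamma$. By (ii), $a\to0$ at infinity. For $j>j_0$, Stokes' theorem gives
$$E_j=\Big|\int_{Y_j}\tr\big(a\wedge d_\Gamma a+\tfrac23a\wedge a\wedge a\big)\Big|\leq C(e_j^2+e_{j+1}^2)\leq C'(E_{j-R}-E_{j+R+1}).$$
Since $E_{j+R+1}\leq E_j$, we obtain $E_{j+R+1}\leq\frac{C'}{1+C'}E_{j-R}$. Hence $E_j$ decays exponentially, and the estimate follows from (ii).
\end{proof}

Let $\Gamma_-\neq\Gamma_+$ be the two flat connections in either order. We denote by $\I_g(\Gamma_-,\Gamma_+)$ the set of $g$-ASD connections on $\tX$ with $\kappa<1$ whose label is $\Gamma_\pm$ as $j\to\pm\infty$. These connections are not flat, so that $\kappa>0$.

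An identification of two $SU(2)$ bundles outside a compact subset of a connected $4$-manifold extends over the complement of a ball. Hence the values of $\kappa$ for two connections that agree outside a compact set differ by an integer. Cutting off $A-\Gamma_\pm$ on the ends does not change $\kappa$. It follows that
\begin{equation}\label{samekappa}
\mbox{all elements of $\I_g(\Gamma_-,\Gamma_+)$, for all $g$, have the same value of $\kappa$.}
\end{equation}

\begin{lemma}\label{limits}
{\rm(i)} Let $g_n\to g$. Suppose that for all large $n$ there is a $g_n$-ASD connection $A_n$ on $X_n$ with $\kappa=1$ which, for each of the two labels, has a run of at least $\sqrt n$ quiet indices with that label. Then $\I_g(\theta,\alpha)$ and $\I_g(\alpha,\theta)$ are both nonempty.

{\rm(ii)} Let $g_n\to g$ and $A_n\in\I_{g_n}(\Gamma_-,\Gamma_+)$. After passing to a subsequence, translating by powers of $T$ and changing gauge, there is $A\in\I_g(\Gamma_-,\Gamma_+)$ such that $e^{\delta|\tau|}\nabla_A^k(A_n-A)\to0$ uniformly, for all $k$ and all $\delta<\delta_0$.
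\end{lemma}

\begin{proof}
In both cases the number of indices that are not quiet is bounded independently of $n$. After passing to a subsequence, they fall into a fixed number of clusters of bounded diameter, separated by gaps whose lengths tend to infinity. We may suppose that the label of each gap is independent of $n$. Translate a given cluster to the origin. By Uhlenbeck's compactness and removable singularity theorems \cite[\S4.4]{DK}, a subsequence converges, away from finitely many points, to a $g$-ASD connection of finite energy on $\tX$. The convergence is smooth on the two adjacent gaps, so that the limit has their labels at its ends.

In case (i) both labels occur among the gaps. Going round $\Z/n$ we find one cluster at which the label changes from $\theta$ to $\alpha$, and another at which it changes back. The two limits are not flat, and the sum of their values of $\kappa$ is at most $1$. Hence each has $\kappa<1$.

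In case (ii) some cluster has $\Gamma_-$ on its left and $\Gamma_+$ on its right. It gives a limit $A\in\I_g(\Gamma_-,\Gamma_+)$. By \eqref{samekappa} no energy is lost. Thus the convergence is smooth on compact sets, and there is $j_0$ such that all $|j|\geq j_0$ are quiet for all large $n$. Lemma \ref{quiet}(iii) gives gauges on the two ends with uniform exponential bounds. We pass to a subsequence along which the connections converge locally in these gauges, and patch them to the gauges on a large compact set as in \cite[\S4.4.2]{DK}. This gives the stated convergence.
\end{proof}

We shall twice use the following result of Freed \& Uhlenbeck; see the proof of \cite[Theorem 3.4]{FU}, or \cite[\S4.3.4]{DK}. It rests on a local computation and unique continuation, and does not require compactness.

\medskip\noindent
(FU) {\it Let $A$ be an ASD connection whose lift to the universal cover is irreducible. Let $\phi$ be a self-dual form with values in $\ad A$ such that $d_A^*\phi=0$. If $\phi$ is pointwise orthogonal to $v(F_A)$ for every bundle map $v:\Lambda^-\to\Lambda^+$, then $\phi=0$.}
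\medskip

\noindent On a closed manifold this implies that, for generic metrics, the moduli space is regular at all such connections.

\begin{proposition}\label{existence}
For every metric $g$ on $X$ the sets $\I_g(\theta,\alpha)$ and $\I_g(\alpha,\theta)$ are nonempty.
\end{proposition}

\begin{proof}
We verify the hypothesis of Lemma \ref{limits}(i), in three steps.

\smallskip{\it Step 1.} Consider ASD connections with $c_2=1$ on $X_n$. None has a reducible lift to the universal cover. For otherwise it would reduce to $U(1)$ on a cover of degree at most two, and its curvature would be a nonzero harmonic $2$-form there, contrary to \eqref{nob2}. We can therefore choose metrics $g_n\to g$ for which the moduli space $\M$ of these connections is a smooth manifold. Its dimension is $8-3(1-b_1+b^+)=8$, and it is orientable by \cite{Do87}. A sequence in $\M$ with no convergent subsequence has a subsequence converging, in the sense of Uhlenbeck, to a pair consisting of a flat connection on $X_n$ and a point of $X_n$.

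The flat connections on $X_n$ that lift to $\alpha$ have holonomy $\eta\oplus\bar\eta$, where $\eta|_G=\omega$ and $\eta(T^n)\in U(1)$ is arbitrary. They form a circle $J$. Each has stabilizer $U(1)$, its adjoint $H^1$ is the tangent line to $J$, and its adjoint $H^2$ vanishes by \eqref{nob2}. In this unobstructed situation the gluing theorem (\cite{Ta88}, \cite[\S4]{Do86}, \cite[\S8.2]{DK}) states the following.

A neighbourhood of $J\times X_n$ in the Uhlenbeck compactification meets $\M$ in a collar $B\times(0,\lambda_0)$. Here $B=\tilde B/SO(2)$, where $\tilde B\to J\times X_n$ is the $SO(3)$ bundle of gluing parameters and $SO(2)$ is the stabilizer modulo its subgroup $\pm1$. The inclusion of $B\times\{\lambda\}$ in the space $\mathcal B^*$ of irreducible connections modulo gauge is homotopic to the map that grafts a small standard instanton onto the flat connection.

Thus $B$ is a closed connected oriented $7$-manifold, an $S^2$ bundle over $J\times X_n$. We denote its projection to $X_n$ by $x$.

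\smallskip{\it Step 2.} We claim that $[B]\neq0$ in $H_7(\mathcal B^*;\Z/3)$. Let $\mathbb E$ be the universal adjoint bundle over $\mathcal B^*\times X_n$ \cite[\S5.1]{DK}. For $c\in H_k(X_n;\Z/3)$ put
$$\mu(c)=p_1(\mathbb E)/c\in H^{4-k}(\mathcal B^*;\Z/3).$$
Let $\mathcal P\to J\times X_n$ be the family of flat line bundles $\C_\eta$, and let $\mathcal N\to B$ be the line bundle associated to $\tilde B\to B$. Outside a neighbourhood of the graph $\Delta\subset B\times X_n$ of $x$, the bundle $\mathbb E$ is $\R\oplus(\mathcal N\otimes\mathcal P^2)$. By the Thom isomorphism, and by restriction to a single copy of $X_n$, it follows that on $B\times X_n$
$$p_1(\mathbb E)=(u\times1+2s\times\xi+1\times\beta)^2\pm4\,{\rm PD}[\Delta].$$
Here $s$ and $\xi$ generate $H^1(J;\Z)$ and $H^1(X_n;\Z)$, the class $\beta$ is torsion, and $u=c_1(\mathcal N)$. On each fibre $S^2$ the class $u$ takes the value $\pm2$, the Euler number of $SO(3)\to S^2$.

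Since $H_1(X_n;\Z/3)$ is two-dimensional, we can choose $\gamma_0,\gamma_1\in H_1(X_n;\Z/3)$ and $c\in H_3(X_n;\Z/3)$ with $\xi(\gamma_0)=1$, $\xi(\gamma_1)=0$ and $c\cdot\gamma_1=1$. Expanding the square, we find that on $B$
\begin{align*}
\mu(\gamma_0)&=\pm4\,us\pm4\,x^*{\rm PD}(\gamma_0),\\
\mu(\gamma_1)&=\pm4\,x^*{\rm PD}(\gamma_1),\\
\mu(c)&=ks\pm4\,x^*{\rm PD}(c)
\end{align*}
for some $k\in\Z/3$. Now $s^2=0$, and ${\rm PD}(\gamma_0){\rm PD}(\gamma_1)=0$ because it has degree $6$. Hence
$$\langle\mu(\gamma_0)\mu(\gamma_1)\mu(c),[B]\rangle=\pm64\,\langle us\,x^*({\rm PD}(\gamma_1){\rm PD}(c)),[B]\rangle=\pm128,$$
which is not zero modulo $3$. This proves the claim.

\smallskip{\it Step 3.} For $\Gamma\in\{\theta,\alpha\}$ let $O_\Gamma\subset\M$ consist of the connections having a run of at least $\sqrt n$ quiet indices with label $\Gamma$. These sets are open. For large $n$ they cover $\M$, because the number of indices that are not quiet is bounded. A connection sufficiently close to an ideal point with flat part lifting to $\Gamma$ lies in $O_\Gamma$.

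Suppose that $O_\alpha\cap O_\theta=\emptyset$. Then $O_\alpha$ is a union of components of $\M$. It contains the collar of Step 1, and it has no ideal limit points outside $J\times X_n$. Removing $B\times(0,\lambda)$ from it leaves a compact oriented $8$-manifold in $\mathcal B^*$ with boundary $B$, which contradicts Step 2. Hence $O_\alpha\cap O_\theta\neq\emptyset$, as required.
\end{proof}

\section{The index of an instanton}

Choose $Z$ as in \eqref{rho} with $\partial Z=3Y_0$, and form $Z_+$ by attaching three copies of $\{\tau\geq0\}$, extending the metric over $Z$. Let $M$ denote either $\tX$ or $Z_+$. Both are manifolds over $G$, so that $\theta$, $\alpha$ and $\C_\omega$ are defined on them. Let $w$ be a smooth function on $M$ equal to $|\tau|$ far out on the ends, and put $L^2_{k,\delta}=e^{-\delta w}L^2_k$.

We use the Fourier--Laplace theory of Taubes (\cite[\S4]{Ta87}; see also \cite[\S4]{MRS}). Let $D$ be an elliptic operator on $M$ that is periodic on each end. For $z\in\C\setminus\{0\}$ let $D_z$ be the operator on $X$ obtained by letting the periodic model act on sections with $f\circ T=zf$. If each $D_z$ with $|z|=1$ is invertible, then $D$ is Fredholm on the unweighted Sobolev spaces. If $D_z$ is invertible for $e^{-\delta}\leq|z|\leq e^\delta$, then every solution of $Df=0$ in $L^2_{0,-\delta}$ belongs to $L^2_{0,\delta}$.

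By \eqref{nob2} the operators $(d^\pm(d^\pm)^*)_z$, with coefficients in any character of $G$, are invertible for $|z|=1$. We fix $\delta>0$ so small that they are invertible for $e^{-\delta}\leq|z|\leq e^\delta$, and so that $\delta<\delta_0$ for both orientations of $X$.

Let $A$ be a connection on $M$ that converges to $\theta$ or $\alpha$ on each end at the rate given by Lemma \ref{quiet}(iii). Denote by $d_A^\dagger$ the formal adjoint of $d_A$ in $L^2_{0,\delta}$, and set
$$D_A=(d_A^\dagger,d_A^+):L^2_{3,\delta}(\Lambda^1\otimes\ad A)\to L^2_{2,\delta}((\Lambda^0\oplus\Lambda^+)\otimes\ad A).$$

\begin{lemma}\label{fredholm}
The operator $D_A$ is Fredholm, and $d_A^\dagger d_A:L^2_{4,\delta}\to L^2_{2,\delta}$ is an isomorphism.
\end{lemma}

\begin{proof}
Up to a compact perturbation, $A$ is flat on the ends. Conjugate by $e^{\delta w}$ and use \eqref{adjoint}. For $|z|=1$ the resulting operators on $X$ are those associated with complexes $\Omega^0\to\Omega^1\to\Omega^+$ twisted by flat line bundles whose holonomy along $T$ has modulus $e^{\pm\delta}$. Such a bundle has no parallel sections, and the second map of the complex is onto by the choice of $\delta$. The Euler characteristic of the complex is zero, since $\chi(X)=\sigma(X)=0$. Hence the complex is exact, and $D_A$ is Fredholm.

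Summing the Poincar\'e inequalities on the sets $W_j\cup W_{j+1}$ from infinity inwards gives $\|f\|_{L^2_{0,\delta}}\leq C\|df\|_{L^2_{0,\delta}}$ for compactly supported functions. By Kato's inequality the same holds for $d_A$. The second assertion follows by the Lax--Milgram theorem and elliptic regularity.
\end{proof}

We write $i(M,A)$ for the index of $D_A$. If $A$ is ASD, the kernel of $D_A$ is isomorphic to $\ker d_A^+/{\rm im}\,d_A$, and its cokernel to that of $d_A^+$. By the implicit function theorem, every connection close to $A$ in $L^2_{3,\delta}$ is gauge equivalent to some $A+a$ with $a$ small and $d_A^\dagger a=0$.

Let $V$ be the flat line bundle given by a character of $G$. We define its complex index $i(M,V)$ in the same way. Let $b^\pm(M,V)$ be the largest dimension of a subspace of $H^2_c(M;V)$ on which the intersection form is positive, respectively negative, definite. Let $h(M,V)$ be the dimension of the space of closed $1$-forms in $L^2_{3,\delta}$ modulo $dL^2_{4,\delta}$. This last number does not depend on the orientation of $M$.

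\begin{lemma}\label{flat}
{\rm(i)} The closed self-dual $V$-valued forms in $L^2$ make up a space of dimension $b^+(M,V)$, and $i(M,V)=h(M,V)-b^+(M,V)$.

{\rm(ii)} $b^\pm(\tX,V)=0$, and $i(\tX,\Gamma)\leq3$ for $\Gamma=\theta,\alpha$.

{\rm(iii)} $b^+(Z_+,V)-b^-(Z_+,V)$ is the signature of $Z$ with coefficients in $V$.
\end{lemma}

\begin{proof}
(i) For $a\in L^2_1$, Stokes' theorem gives $\|d^+a\|=\|d^-a\|$. Thus the kernel has dimension $h(M,V)$. The cokernel is dual to the space $\mathcal H$ of closed self-dual forms in $L^2_{0,-\delta}$. These are annihilated by $d^+(d^+)^*$, so by the choice of $\delta$ they lie in $L^2$.

If $b^+>\dim\mathcal H$, there is a closed compactly supported $2$-form $\psi$ orthogonal to $\mathcal H$ with $\int\psi\wedge\bar\psi>0$. Then $\psi^+=d^+a$ for some $a\in L^2_{3,\delta}$. The form $\psi-da$ is anti-self-dual and has the same self-intersection as $\psi$, a contradiction.

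Conversely, let $\phi\in\mathcal H$. By \eqref{acyclic}, on each segment $W_j$ of an end we have $\phi=d\zeta_j$, where $\zeta_j$ depends linearly on $\phi$ and $\|\zeta_j\|_{L^2(W_j)}\leq C\|\phi\|_{L^2(W_j)}$. Cutting off $\zeta_j$ across $W_j$ on each end produces closed compactly supported forms that converge to $\phi$ in $L^2$. Since the intersection form is positive definite on $\mathcal H$, we obtain $b^+\geq\dim\mathcal H$.

(ii) The first assertion follows from \eqref{acyclic}. So does the fact that a closed $1$-form in $L^2_{3,\delta}$ on $\tX$ can be written as $df$. By the Poincar\'e inequality there are parallel sections $f_\pm$ such that $f-f_\pm\in L^2_{4,\delta}$ on the two ends. The class of $df$ is determined by $f_+-f_-$, so that $h(\tX,V)\leq1$. Now use \eqref{adjoint}.

(iii) By \eqref{acyclic} the intersection form of $\tau^{-1}[0,j]$ vanishes. By Novikov additivity, all the compact manifolds $Z\cup3\,\tau^{-1}[0,j]$ therefore have the signature of $Z$. Their invariants $b^\pm$ increase with $j$ to those of $Z_+$, which are finite by (i).
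\end{proof}

\begin{lemma}\label{index}
If $A\in\I_g(\Gamma_-,\Gamma_+)$ then
\begin{equation}\label{formula}
3\,i(\tX,A)=24\,\kappa(A)+i(Z_+,\Gamma_+)-i(Z_+,\Gamma_-)+3\,i(\tX,\Gamma_-).
\end{equation}
\end{lemma}

\begin{proof}
Without changing $\kappa$ or the index, we may replace $A$ by a connection equal to $\Gamma_-$ for $\tau\leq1$ and to $\Gamma_+$ for large $\tau$. Cut $(Z_+,\Gamma_-)$ along $\partial Z$, cut three copies of $(\tX,A)$ along $Y_0$, and exchange the positive ends. We obtain three copies of $(\tX,\Gamma_-)$ and a connection $A'$ on $Z_+$ that is equal to $\Gamma_+$ at infinity. By excision (\cite[\S7.1]{DK}, \cite[\S4]{GL}) the sum of the indices is unchanged, so that
$$i(Z_+,\Gamma_-)+3\,i(\tX,A)=i(Z_+,A')+3\,i(\tX,\Gamma_-).$$
Relative to the ends, the bundle carrying $A'$ is obtained from that carrying $\Gamma_+$ by inserting the charge $\kappa(A')=3\kappa(A)$ in a ball. By excision again, $i(Z_+,A')=i(Z_+,\Gamma_+)+8\kappa(A')$.
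\end{proof}

\begin{proposition}\label{generic}
If $A\in\I_g(\Gamma_-,\Gamma_+)$ then $i(\tX,A)\geq0$.
\end{proposition}

\begin{proof}
By \eqref{samekappa} and \eqref{formula} all elements of $\I_g(\Gamma_-,\Gamma_+)$ have the same index. We assume that it is negative and construct a periodic metric for which Proposition \ref{existence} fails.

Let $\K$ be the set of gauge classes in $\I_g(\Gamma_-,\Gamma_+)$ whose centre of energy $\int\tau|F_A|^2/\int|F_A|^2$ lies in $[0,1]$. Every element has a translate in $\K$, and by Lemma \ref{limits}(ii) the set $\K$ is compact in the topology of $L^2_{3,\delta}$.

A small bundle map $v:\Lambda^-\to\Lambda^+$ determines a metric $g_v$ with the same volume form as $g$, whose anti-self-dual forms are the graph of $v$. Given $A\in\K$ and a finite-dimensional space $\V$ of such maps, bounded with all derivatives, define
$$\Psi_A(a,v)=\big(d_A^\dagger a,\ F^+_{A+a}-v(F^-_{A+a})\big),\qquad a\in L^2_{3,\delta},\ v\in\V.$$
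This is a smooth map into $L^2_{2,\delta}$. Its derivative at the origin is onto if and only if
\begin{equation}\label{onto}
{\rm im}\,d_A^++\{v(F_A):v\in\V\}=L^2_{2,\delta}(\Lambda^+\otimes\ad A).
\end{equation}

The lift of $A$ to $\hat X$ is irreducible. Otherwise its curvature would give a nonzero closed anti-self-dual $L^2$ form on $\hat X$, and hence one on $\tX$ with coefficients in a character of $G$. This is excluded by Lemma \ref{flat}, with the orientation reversed. By (FU), no nonzero element of the cokernel of $d_A^+$ annihilates $v(F_A)$ for all compactly supported $v$. Thus \eqref{onto} holds for some finite-dimensional space of compactly supported maps.

For compactly supported $v$ let $v^q=\sum_{k\in\Z}(T^{qk})^*v$. Since $F_A\in L^2_{2,\delta}$, we have $v^q(F_A)\to v(F_A)$ in this space as $q\to\infty$. Surjectivity is an open condition. Hence \eqref{onto} continues to hold when each $v$ is replaced by $v^q$ and $A$ by a nearby connection, provided $q$ is large. By the compactness of $\K$ there are therefore an integer $q$, and a finite-dimensional space $\V$ of $T^q$-invariant maps, such that \eqref{onto} holds for every $A\in\K$. Adding translates, we may suppose that $\V$ is invariant under $T^*$.

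For each $A\in\K$ the zero set of $\Psi_A$ near the origin is now a manifold of dimension $i(\tX,A)+\dim\V<\dim\V$. Its projection $E_A\subset\V$ has measure zero. Moreover $A$ has a neighbourhood such that, whenever $v$ is small and this neighbourhood contains a $g_v$-ASD connection, $v$ belongs to $E_A$. Cover $\K$ by finitely many of these neighbourhoods. Let $E$ be the union of the corresponding sets $E_A$ and their images under the powers of $T^*$. It has measure zero, so that we can choose $v_n\in\V\setminus E$ with $v_n\to0$.

Each $g_{v_n}$ is a metric on $X_q$. Proposition \ref{existence}, applied to $X_q$, gives $A_n\in\I_{g_{v_n}}(\Gamma_-,\Gamma_+)$. By Lemma \ref{limits}(ii), translates of a subsequence converge to an element of $\K$. Hence $v_n\in E$ for some $n$, a contradiction.
\end{proof}

\begin{theorem}\label{bound}
If $X$ is a smooth manifold of lens type then $|\rho(X)|<11$.
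\end{theorem}

\begin{proof}
By Propositions \ref{existence} and \ref{generic}, for both orders of $\Gamma_-,\Gamma_+$ there is an instanton with $\kappa<1$ and nonnegative index. Formula \eqref{formula} and Lemma \ref{flat}(ii) give
$$|i(Z_+,\theta)-i(Z_+,\alpha)|<24+9=33.$$
By \eqref{adjoint} and Lemma \ref{flat}(i) this says that
$$2\,\big|h(Z_+,\C)-h(Z_+,\C_\omega)-b^+(Z_+,\C)+b^+(Z_+,\C_\omega)\big|<33.$$
The same argument applied to $X$ with the opposite orientation gives this inequality with $b^-$ in place of $b^+$. Subtracting, and using Lemma \ref{flat}(iii), we obtain
$$6\,|\rho(X)|=2\,|\sigma_\omega(Z)-\sigma(Z)|<66.\qedhere$$
\end{proof}

\begin{remark}{\rm
We have not tried to optimize the constant; for $S^1\times L(3,1)$ one has $|\rho|=\frac13$. The hypothesis on the fundamental group is essential. If $Y$ is as in the proof of Proposition \ref{fake}, the smooth manifold $S^1\times Y$ has the same twisted homology and the same invariant $\rho$ as $N_r$. Its infinite cyclic cover, however, carries irreducible flat connections, and Lemma \ref{quiet} fails for it.}
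\end{remark}

\section{Domains and knots that cannot be smoothed}

Two compact manifolds with connected boundaries and homeomorphic interiors have $h$-cobordant boundaries. Indeed, a collar of each boundary can be nested inside a collar of the other, and the region between them is an invertible cobordism. We also recall that, by \cite[Theorem 5.1]{BZ}, every bounded domain of class $C^0$ is homeomorphic to one of class $C^\infty$.

\begin{theorem}\label{five}
Let $r\geq3$. The manifold $N_r$ has no smooth structure. It is the boundary of a bounded locally flat domain $\Omega\subset\R^5$ that is not homeomorphic to any bounded domain of class $C^0$.
\end{theorem}

\begin{proof}
Since $|\rho(N_r)|\geq12-\frac13>11$, the first assertion follows from Theorem \ref{bound}. Embed $N_r$ in $S^5$ by Proposition \ref{fake}, remove a point from one complementary component, and let $\Omega\subset\R^5$ be the other.

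Suppose that $\Omega$ were homeomorphic to a bounded domain $\Omega'$ of class $C^\infty$. Then $\partial\Omega'$ would be connected and $h$-cobordant to $N_r$. The Whitehead group of $\Z\times G$ vanishes, by the Bass--Heller--Swan decomposition and the vanishing of ${\rm Wh}(G)$, $\tilde K_0(\Z G)$ and $NK_1(\Z G)$ (see \cite{Bass,Harmon}). The topological $s$-cobordism theorem holds in dimension five for abelian fundamental groups \cite[Theorem 7.1A]{FQ}. Hence $N_r$ would be homeomorphic to the smooth manifold $\partial\Omega'$, a contradiction.
\end{proof}

\begin{example}\label{four}{\rm
For $m=4$ no gauge theory is needed. By Freedman \cite{Freedman} the Poincar\'e homology sphere $\Sigma$ bounds a compact contractible topological manifold whose double is $S^4$. Its interior is thus a bounded locally flat domain $\Omega\subset\R^4$. Suppose that $\Omega$ were homeomorphic to a bounded domain $\Omega'$ of class $C^\infty$. Then $\partial\Omega'$ would have the same fundamental group as $\Sigma$, and by Perelman's theorem \cite{MT} it would be diffeomorphic to $\Sigma$. But $\Sigma$ has Rokhlin invariant one, and so bounds no smooth contractible manifold.}
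\end{example}

Combining Theorems \ref{positive} and \ref{five} with Example \ref{four}, we obtain the answer to the question with which we began.

\begin{theorem}
Let $m\geq2$. Every bounded locally flat domain in $\R^m$ has smooth approximations if and only if $m\neq4,5$. For $m=4$ and $m=5$ there are bounded locally flat domains that are not homeomorphic to any bounded domain of class $C^0$.
\end{theorem}

Finally we apply Theorem \ref{bound} in codimension two.

\begin{theorem}\label{knots}
There are infinitely many pairwise inequivalent locally flat $2$-spheres in $S^4$, all with group $\langle a,t\mid a^3=1,\ tat^{-1}=a^{-1}\rangle$, none of which is carried to a smooth submanifold by any homeomorphism of $S^4$.
\end{theorem}

\begin{proof}
Let $r\geq3$, and take a locally flat loop in $N_r'$ representing $t$. Replace a tubular neighbourhood $S^1\times D^3$ of it by $D^2\times S^2$. Since $t$ normally generates $\pi_1(N_r')$ and $\chi(N_r')=0$, the result is simply connected and has Euler characteristic $2$. It is therefore homeomorphic to $S^4$ \cite{Freedman}. The sphere $\{0\}\times S^2$ is locally flat and has the stated group.

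Normal bundles of locally flat surfaces are unique \cite[\S9.3]{FQ}, so that $N_r'$ is recovered, up to homeomorphism, by surgery on this sphere. The values of $|\rho|$ for the double covers distinguish the knots for different $r$. If one of the knots were equivalent to a smooth one, then $N_r'$ and its double cover would be smoothable, contrary to Proposition \ref{fake}(ii) and Theorem \ref{bound}.
\end{proof}

\begin{remark}{\rm
Our results do not characterize the individual domains in $\R^4$ or $\R^5$ that have smooth approximations. In particular we do not know whether every bounded locally flat domain in $\R^5$ with boundary homeomorphic to $S^1\times S^3$ has them. There is no torsion in that case, and the argument of Proposition \ref{existence} gives no information.}
\end{remark}

\end{document}
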